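\documentclass[11pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\dive}{div}
\newcommand{\vp}{\varphi}
\newcommand{\hp}{\widehat\varphi}
\newcommand{\vb}{\mathbf v}
\newcommand{\ep}{\varepsilon}
\newcommand{\oO}{\overline\Omega}

\title{EXACT CONTROLLABILITY OF ADVECTION--DIFFUSION AND NONLOCAL
CAHN--HILLIARD EQUATIONS BY AN INCOMPRESSIBLE VELOCITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask which concentration profiles can be produced exactly by stirring with a
smooth divergence free velocity. The usual route through the linearized system is
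closed, because that system may miss infinitely many directions. For the
advection--diffusion equation on a torus or in a smooth bounded domain of dimension
$d\ge2$, we determine the reachable set completely. A smooth profile, compatible
with the boundary condition, can be reached from a nonconstant initial state if and
only if it is strictly majorized by that state and its gradient has no zero of
infinite order. It can then be reached in every sufficiently short time. The same
conditions are sufficient for the periodic nonlocal Cahn--Hilliard equation with
degenerate mobility, logarithmic potential and any kernel in $W^{1,1}$. The proof
uses the adjoint system to evaluate the second-order response of the state to
rapidly oscillating velocities.
\end{abstract}

\noindent{\bf Key words.} Exact controllability, reachable set, bilinear control,
incompressible stirring, nonlocal Cahn--Hilliard equation, majorization

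\smallskip
\noindent{\bf AMS subject classifications.} 93B05, 93B03, 93C20, 35R09, 35B27

\section{Introduction}

The subject of this paper is a mixture of two constituents that diffuse, possibly
interact, and are carried by an incompressible flow that we are free to choose. We
want to know whether the flow can be arranged so that, at a given time, the
concentration coincides with a prescribed profile. This is the ideal outcome in any
process where a composition has to be shaped by stirring alone, with no material
added or removed.

As a model we take the convective nonlocal Cahn--Hilliard equation with degenerate
mobility and logarithmic potential. Without convection it was derived from a lattice
gas by Giacomin and Lebowitz \cite{GL}; for its well-posedness we refer to
\cite{GL,GZ} and, in the convective case, to \cite{FGR}. If the interaction is
switched off, it becomes the advection--diffusion equation for a passive scalar.

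The use of the velocity as a control for this model is due to Rocca and Sprekels
\cite{RS}. They exploited the cancellation between the degeneracy of the mobility
and the singularity of the potential to prove stability estimates, to differentiate
the control-to-state mapping, and to derive optimality conditions for a tracking
problem through an adjoint system. A version coupled to the Navier--Stokes equations
was treated in \cite{FGS}. Results of this kind describe best approximations to a
target and leave aside whether the target is attained.

As to controllability, the local Cahn--Hilliard equation has been studied with
additive controls in \cite{HMT} and with multiplicative controls of order zero in
\cite{MM}. Duprez and Lissy \cite{DL} proved local controllability to trajectories
for the Fokker--Planck equation by a localized drift, which is not required to be
divergence free. For incompressible drifts, much is known about the speed of
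relaxation to the uniform state (see, e.g., \cite{CKRZ,MD}), and in the absence of
diffusion every rearrangement can be realized approximately \cite{Sh,BG}. The
closest exact result is due to Rowan \cite{Ro}. In order to produce superexponential
decay on the torus, he steered suitable single Fourier modes exactly onto multiples
of other single modes by shear flows. We are not aware of a description of the
exactly reachable states in the literature, even for the passive scalar.

Let $d\ge2$. We consider two settings:
\begin{itemize}
\item[{\bf (P)}] $\Omega=(\mathbb R/2\pi\mathbb Z)^d$, and the interaction kernel $k$
belongs to $W^{1,1}(\Omega)$;
\item[{\bf (N)}] $\Omega\subset\mathbb R^d$ is a bounded connected open set with
$C^\infty$ boundary and outer normal $\mathbf n$, and $k=0$.
\end{itemize}
Statements about $\partial\Omega$ are void in case (P), which includes the periodic
Newton and Gaussian kernels and the usual mollifiers. The problem is the following.

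\medskip\noindent
{\bf (EC)} Given $\vp_0$, $\psi$ and $T>0$, find $\vb\in\mathcal V_T$ such that the
solution to the state system
\begin{align}
&\vp_t-\dive(m(\vp)\nabla\mu)=-\vb\cdot\nabla\vp
   &&\text{in }\Omega\times(0,T),\label{s1}\\
&\mu=f'(\vp)+w,\qquad w=k*(1-2\vp)&&\text{in }\Omega\times(0,T),\\
&m(\vp)\nabla\mu\cdot\mathbf n=0&&\text{on }\partial\Omega\times(0,T),\\
&\vp(0)=\vp_0&&\text{in }\Omega,\label{s4}
\end{align}
satisfies $\vp(T)=\psi$.

\medskip\noindent
The control space is
\[
\mathcal V_T:=\{\vb\in C^\infty(\oO\times[0,T])^d:\ \dive\vb=0,\
\vb\text{ vanishes to infinite order on }\partial\Omega\times[0,T]\},
\]
and $\mathcal R_T(\vp_0)$ denotes the set of all $\psi$ for which (EC) is solvable.
The potential and the mobility are
$f(\vp)=\vp\log\vp+(1-\vp)\log(1-\vp)$ and $m(\vp)=\vp(1-\vp)$. Since $mf''=1$, we
read \eqref{s1}--\eqref{s4}, as in \cite{RS}, in the semilinear form
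\begin{equation}\label{state}
\vp_t+\vb\cdot\nabla\vp=\Delta\vp+\dive F(\vp),\qquad
F(\vp):=-2\,m(\vp)\,\nabla k*\vp,
\end{equation}
with $\partial_{\mathbf n}\vp=0$ on $\partial\Omega$. For $k=0$ we have $F=0$, and the
restriction $0\le\vp\le1$ used below is only a normalization.

Two notions enter the answer. For $g\in L^\infty(\Omega)$ and $s\in\mathbb R$ put
$E_g(s):=\int_\Omega(g-s)_+$. If $g$ and $\chi$ have the same integral, we write
$g\preceq\chi$ when $E_g\le E_\chi$ on $\mathbb R$. This is the classical
majorization order. If $g$ is also continuous on $\oO$, we write
\begin{equation}\label{strict}
g\prec\chi\quad\text{when}\quad E_g(s)<E_\chi(s)\ \text{ for all }
s\in[\min g,\max g].
\end{equation}
Thus $g\prec\chi$ says that $g$ is strictly better mixed than $\chi$. Next, a
\emph{flat point} of $\psi\in C^\infty(\oO)$ is a point of $\oO$ at which all
derivatives of $\psi$ of positive order vanish. Morse functions and nonconstant
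analytic functions have no flat points.

We show that (EC) is solvable for all small $T$ if $\psi$ is smooth, is compatible
with the boundary condition, has no flat point, and satisfies $\psi\prec\vp_0$
(Theorem~\ref{main}). The target need not be analytic, and it need not lie on an
uncontrolled trajectory. For $k=0$ and nonconstant $\vp_0$, these conditions are also
necessary for solvability at any time (Theorem~\ref{char}).

The derivative of the control-to-state mapping does not suffice for this purpose. For
instance, in case (P) with $k=0$, linearize at $\vb=0$ and
$\vp=\frac12+\frac14e^{-t}\cos x_1$. The range of the derivative is then orthogonal
to $\cos \ell x_1$ for every $\ell$. We therefore carry the scheme of \cite{RS}
(stability, linearized system, adjoint system) to second order. At that order an
oscillating velocity acts as an additional diffusivity, as is well known in
homogenization \cite{FP}. This effect has a sign. We keep a small amount of extra
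diffusion in reserve up to the final time, and remove errors by modulating it.

Several ideas are borrowed. Second-order expansions at an uncontrollable
linearization go back to \cite{CC}. The cancellation of errors by squares of
oscillations, with a positive reserve, comes from Nash \cite{Na}; see \cite{MS} for
transport equations and \cite{AV} for iterated homogenization. Successive corrections
on shrinking time intervals were used in \cite{LR} and \cite{Ro}.

\paragraph{Plan of the paper.}
Section~\ref{sec2} lists the hypotheses and provides the basic estimates for the
state system. In Section~\ref{sec3} we first establish approximate controllability,
then construct the correcting velocities, and finally prove the main theorems.

\medskip
We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$, $e_1,\dots,e_d$ for the standard
basis, and $(a\otimes b)g:=(b\cdot g)\,a$. The periodic or Neumann heat semigroup is
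denoted by $e^{t\Delta}$, and $\mathcal N$ is the inverse of $-\Delta$ on functions
with zero mean. We will use the standard estimates, valid for $0<t\le1$ and $\ell\ge0$,
\begin{align}
&\|e^{t\Delta}g\|_{C^\ell}\le C_\ell\, t^{-\ell/2}\|g\|_\infty,\qquad
\|e^{t\Delta}g\|_{C^\ell}\le C_\ell\, t^{-(\ell+d)/2}\|g\|_1,\qquad
\|\nabla\mathcal Ng\|_{C^\ell}\le C_\ell\|g\|_{C^\ell},\label{heat1}\\
&\|\nabla e^{t\Delta}g\|_1\le C\,t^{-1/2}\|g\|_1,\qquad
\|e^{t\Delta}\dive G\|_\infty\le C\,t^{-1/2}\|G\|_\infty
\quad\text{if }G=0\text{ on }\partial\Omega.\label{heat2}
\end{align}

\section{Well-posedness and stability of the state system}\label{sec2}

Let $\mathcal D$ be the set of all $\psi\in C^\infty(\oO)$ with
$\partial_{\mathbf n}\Delta^\ell\psi=0$ on $\partial\Omega$ for every $\ell\ge0$. In
case (P) this is just $C^\infty(\Omega)$. Our hypotheses are these.
\begin{itemize}
\item[{\bf (H1)}] $d\ge2$, and either (P) or (N) holds.
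\item[{\bf (H2)}] $\vp_0$ is measurable, and $0\le\vp_0\le1$.
\item[{\bf (H3)}] $\psi\in\mathcal D$, $0\le\psi\le1$, and $\psi$ has no flat point.
\end{itemize}
Hypothesis (H1) is in force from now on. Since $\nabla k\in L^1(\Omega)^d$, the flux
$F$ is a continuous cubic polynomial on $L^\infty(\Omega)$ and on each $C^\ell(\oO)$.

The first result is essentially known \cite{GL,GZ,FGR}. We indicate the proof in order
to record how the bounds depend on $\vb$.

\begin{proposition}\label{wp}
Let {\rm (H2)} hold and $\vb\in\mathcal V_T$. Then \eqref{state} has a unique weak
solution $\vp\in C^0([0,T];L^2(\Omega))\cap L^2(0,T;H^1(\Omega))$ with $\vp(0)=\vp_0$
and $0\le\vp\le1$. It is smooth on $\oO\times(0,T]$, and $\int_\Omega\vp$ is constant.
With $C$ depending only on $\Omega$ and $k$, we have, for $0\le t-s\le1$ and every
convex $H\in C^2([0,1])$,
\begin{align}
&\int_s^t\|\nabla\vp\|_2^2\le C,\qquad
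\int_\Omega H(\vp(t))\le\int_\Omega H(\vp(s))+C\,(t-s)\max H'',\label{entropy}\\
&\|\vp(t)-e^{(t-s)\Delta}\vp(s)\|_\infty\le
C\big(1+\|\vb\|_{L^\infty(\Omega\times(s,t))}\big)(t-s)^{1/2}.\label{duh}
\end{align}
\end{proposition}

\begin{proof}
Truncate the argument of $F$ to $[0,1]$. The resulting mapping is bounded and Lipschitz
continuous on $L^2(\Omega)$, so the contraction principle gives a unique weak solution.
The truncated flux vanishes wherever $\vp\notin(0,1)$. Testing by $(\vp-1)_+$ and
$(-\vp)_+$ therefore shows that $0\le\vp\le1$. Since the flux is bounded, $\vp$ is
H\"older continuous for $t>0$. Since $F$ preserves the parabolic H\"older spaces,
Schauder estimates then give smoothness.

Now test by $H'(\vp)$. The convective term drops out, and
\[
\frac{d}{dt}\int_\Omega H(\vp)+\frac12\int_\Omega H''(\vp)|\nabla\vp|^2
\le\frac12\int_\Omega H''(\vp)|F(\vp)|^2\le C\max H''.
\]
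This yields \eqref{entropy} and, for linear $H$, conservation of mass. Finally,
\eqref{duh} follows from Duhamel's formula and \eqref{heat2}, applied to the flux
$F(\vp)-\vp\vb$.
\end{proof}

We also need to compare the state with approximate solutions.

\begin{proposition}\label{stab}
Let $\vp$ be a solution as above on an interval $I=[s,s']$ of length at most $1$, and
let $|\vb|\le1$ there. Suppose that $\Phi$ is smooth, $|\Phi|\le2$,
$\partial_{\mathbf n}\Phi=0$ on $\partial\Omega$, and
\[
\Phi_t+\vb\cdot\nabla\Phi-\Delta\Phi-\dive F(\Phi)=R_0+\dive R_1,
\]
where $R_1=0$ on $\partial\Omega$. Then $z:=\vp-\Phi$ satisfies, with
$C=C(\Omega,k)$,
\[
\|z\|_{L^\infty(\Omega\times I)}+\|\nabla z\|_{L^2(\Omega\times I)}
\le C\big(\|z(s)\|_\infty+\|R_0\|_{L^\infty(\Omega\times I)}
+\|R_1\|_{L^\infty(\Omega\times I)}\big).
\]
\end{proposition}

\begin{proof}
We have $z_t-\Delta z=\dive G-R_0$, where $G:=F(\vp)-F(\Phi)-z\vb-R_1$ obeys
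$\|G(t)\|_\infty\le C\|z(t)\|_\infty+\|R_1(t)\|_\infty$. Duhamel's formula,
\eqref{heat2}, and Gronwall's lemma with the kernel $t^{-1/2}$ give the bound for $z$.
Testing by $z$ then gives the bound for $\nabla z$.
\end{proof}

\section{Exact controllability}\label{sec3}

We begin with approximate controllability. The following lemma uses the classical
device of permuting cubes by incompressible flows \cite{Sh,BG}.

\begin{lemma}\label{perm}
Let $g,\chi\in L^\infty(\Omega)$ and $g\preceq\chi$. Then $g$ is the weak limit in
$L^2(\Omega)$ of a sequence of functions $\chi\circ X^{-1}$, where each $X$ is the
time-one flow map of a divergence free field in $C_c^\infty(\Omega\times(0,1))^d$.
\end{lemma}

\begin{proof}
Two congruent cubes in $\Omega$ with a common face can be exchanged by such a flow, up
to a set of arbitrarily small measure and without moving other points. Indeed, their
union is the product of a planar rectangle, which we center at the origin, and a cube
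of dimension $d-2$. Let $\sigma$ be a norm on the plane, smooth away from $0$, whose
unit ball lies inside the rectangle and nearly fills it. By homogeneity, all nontrivial
orbits of $\nabla^\perp\sigma^2$ have the same period. By symmetry, the flow over half a
period is $x\mapsto-x$. Multiply this field by a cutoff function of $\sigma$ supported
in $(0,1)$ and by a cutoff in the other $d-2$ variables. It remains divergence free,
and a change of the time parameter gives the exchange. By composition, every
permutation of a finite family of grid cubes that is connected through faces can be
realized in the same approximate sense.

By Ryff's theorem \cite{Ry}, $g\preceq\chi$ implies $g=P\chi$ for a positive linear
operator $P$ on $L^1(\Omega)$ that preserves constants and integrals. Take a
face-connected family $Q_1,\dots,Q_L\subset\Omega$ of small grid cubes that covers
$\Omega$ up to a set of small measure $\theta$, and put
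$\pi_{ab}:=|Q_1|^{-1}\int_{Q_a}P\mathbf 1_{Q_b}$. The row and column sums of this matrix
are at most $1$, and $|Q_1|\sum_{a,b}\pi_{ab}\ge|\Omega|-2\theta$.

Divide each cube into $M$ congruent subcubes. There is a permutation of the subcubes
that sends, for all $a,b$, at least $\lfloor M\pi_{ab}\rfloor$ of them from $Q_b$ to
$Q_a$. If $M$ is large and $X$ realizes this permutation accurately enough, then
\[
\sum_{a,b}\Big|\,|Q_a\cap X(Q_b)|-\int_{Q_a}P\mathbf 1_{Q_b}\Big|\le2\theta+o(1),
\]
where the last term is as small as we wish. Now let the mesh and $\theta$ tend to zero.
The averages over the cubes of $\chi$, and of any $\zeta\in L^\infty(\Omega)$, converge
boundedly in $L^1(\Omega)$ to these functions. Both $P$ and composition with $X^{-1}$ are
contractions on $L^1(\Omega)$ and $L^\infty(\Omega)$. Hence
$\int_\Omega\zeta\,(\chi\circ X^{-1})\to\int_\Omega\zeta\,P\chi$.
\end{proof}

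\begin{proposition}\label{approx}
Let {\rm (H2)} hold, and let $\vp^0$ be the solution with $\vb=0$. Suppose that $T_1>0$
and that $g\in C^0(\oO)$ satisfies $g\preceq\vp^0(t)$ for all $t\in[0,T_1]$. Then, for
each $\theta>0$, there is a divergence free $\vb\in C_c^\infty(\Omega\times(0,T_1))^d$
whose state satisfies $\|\vp(T_1)-g\|_\infty\le\theta$.
\end{proposition}

\begin{proof}
Fix $0<s<\min\{1,T_1\}$ with $Cs^{1/2}+\|e^{s\Delta}g-g\|_\infty\le\theta/2$, where $C$
is the constant in \eqref{duh}. Put $t_*:=T_1-s$ and $\chi:=\vp^0(t_*)$. The operator
$e^{s\Delta}$ is compact from $L^2(\Omega)$ into $C^0(\oO)$. Lemma~\ref{perm} thus
provides a field $\mathbf u$ whose flow map $X$ satisfies
$\|e^{s\Delta}(\chi\circ X^{-1}-g)\|_\infty\le\theta/4$.

For small $\tau>0$, let $\vb(t):=\tau^{-1}\mathbf u(1+(t-t_*)/\tau)$ on
$(t_*-\tau,t_*)$ and $\vb:=0$ at all other times. Given $\zeta_1\in C^\infty(\oO)$, let
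$\zeta$ solve $\zeta_t+\vb\cdot\nabla\zeta=0$ with $\zeta(t_*)=\zeta_1$. Its spatial
gradient is bounded independently of $\tau$. By \eqref{entropy},
\[
\int_\Omega\vp(t_*)\zeta_1-\int_\Omega\vp^0(t_*-\tau)\,(\zeta_1\circ X)
=-\int_{t_*-\tau}^{t_*}\!\int_\Omega(\nabla\vp+F(\vp))\cdot\nabla\zeta=O(\tau^{1/2}).
\]
So $\vp(t_*)\to\chi\circ X^{-1}$ weakly in $L^2(\Omega)$ as $\tau\to0$, and
$\|e^{s\Delta}(\vp(t_*)-g)\|_\infty\le\theta/2$ for small $\tau$. It remains to apply
\eqref{duh} on $[t_*,T_1]$, where $\vb=0$.
\end{proof}

We now turn to hitting a target exactly. Let $\psi$ satisfy (H3), and shift time so
that the final time is $t=0$. From here on, $C$, $C_\ell$, the constants in $O(\cdot)$,
and the meaning of ``$j$ large'' depend only on $\Omega$, $k$, $\psi$ and the auxiliary
functions fixed below, unless stated otherwise. In particular, \emph{they do not depend
on the sequence $(\ep_j)$ or on the errors $y_j$ introduced below}.

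\paragraph{A formal trajectory and the linearized system.}
Differentiating \eqref{state} with $\vb=0$ formally in time determines functions
$\psi^{(0)}=\psi,\psi^{(1)},\psi^{(2)},\dots$, which would be the time derivatives at
$t=0$ of a solution ending at $\psi$. They belong to $\mathcal D$; in case (N),
$\psi^{(\ell)}=\Delta^\ell\psi$. For $\ell\ge1$ they have zero mean. By Borel's
construction there are cutoffs $\kappa_\ell$, equal to $1$ near $t=0$, such that
\[
\hp(t):=\psi+\sum_{\ell\ge1}\kappa_\ell(t)\,\frac{t^\ell}{\ell!}\,\psi^{(\ell)}
\]
converges in $C^\infty(\oO\times[-1,0])$. Then $\hp(t)\in\mathcal D$ and
$\int_\Omega\hp(t)=\int_\Omega\psi$, and the residual satisfies
\begin{equation}\label{rho}
\rho:=\hp_t-\Delta\hp-\dive F(\hp),\qquad
\|\rho(t)\|_\infty\le C_\ell|t|^\ell\quad\text{for all }\ell.
\end{equation}
The absence of flat points is used only through the next lemma.

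\begin{lemma}\label{sub}
There is $\gamma\in(0,1]$ such that
$|\{x\in\Omega:|\nabla\hp(x,t)|\le s\}|\le Cs^\gamma$ for all $s>0$ and all $t$ close
to $0$.
\end{lemma}

\begin{proof}
Extend $\hp$ smoothly across $\partial\Omega$. For each $x_0\in\oO$ there are $\ell\ge1$
and a unit vector $e$ with $\partial_e^\ell\psi(x_0)\ne0$. Hence
$|\partial_e^\ell\hp|\ge c>0$ in a ball about $x_0$, for $t$ close to $0$. If $\ell=1$,
the set in question does not meet this ball for $s<c$.

If $\ell\ge2$, we use the elementary sublevel estimate (see \cite{CCW}): a function $u$
with $|u^{(\ell-1)}|\ge c$ on an interval satisfies
$|\{|u|\le s\}|\le C_\ell(s/c)^{1/(\ell-1)}$ there. We apply it to $\partial_e\hp$ on the
chords parallel to $e$. Fubini's theorem and a finite covering of $\oO$ complete the
proof.
\end{proof}

Fix an integer $N$ with $\gamma N\ge d+7$. For $j\ge1$ set
\[
\delta_j:=2^{-j},\qquad t_j:=-2\delta_j,\qquad I_j:=[t_j,t_{j+1}],\qquad
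\Lambda_j:=\delta_j^{-2N},\qquad n_j:=\Lambda_j^6.
\]
Thus $I_j$ has length $\delta_j$, and $n_j$ is an integer. The linearization of the
state equation at $\hp$ is $\eta_t=\mathcal L(t)\eta$, where
\[
\mathcal L(t)\eta:=\Delta\eta+\dive(F'(\hp)\eta),\qquad
F'(\hp)\eta=-2m'(\hp)\,\eta\,\nabla k*\hp-2m(\hp)\,\nabla k*\eta .
\]
Let $\eta_i$ be the Taylor polynomial in $t-t_i$, of degree $N+1$, of the formal solution
to this equation with $\eta_i(t_i)=-\Delta\hp(t_i)$. Its coefficients belong to
$\mathcal D$, have zero mean, and are bounded in every $C^\ell(\oO)$ uniformly in $i$.
Therefore
\begin{equation}\label{eta}
\|\eta_i(t)\|_\infty\le C,\qquad
\|(\partial_t-\mathcal L)\eta_i(t)\|_\infty\le C|t-t_i|^{N+1}\qquad\text{on }[-1,0].
\end{equation}

Let $(\ep_j)$ be a positive sequence with $\ep_{j+1}\le\ep_j/2$, to be chosen later.
Define
\begin{equation}\label{psij}
h_j:=\sum_{i>j}\ep_i\eta_i,\qquad
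\psi_j:=\hp(t_j)-\ep_j\Delta\hp(t_j)+h_j(t_j).
\end{equation}
Then $\int_\Omega\psi_j=\int_\Omega\psi$, and by \eqref{eta},
\begin{equation}\label{hj}
\psi_{j+1}=(\hp+h_j)(t_{j+1}),\quad \|\psi_j-\hp(t_j)\|_\infty\le C\ep_j,\quad
\|(\partial_t-\mathcal L)h_j\|_{L^\infty(\Omega\times I_j)}\le C\ep_j\delta_j^{N+1}.
\end{equation}
The functions $\psi_j$ are intermediate targets. The term $-\ep_j\Delta\hp(t_j)$ is the
reserve mentioned in the introduction: it will be removed by extra diffusion of size
$\ep_j$ just after $t_j$.

\paragraph{Oscillating controls.}
Fix a large $j$, and omit the index from $\delta_j,\Lambda_j,n_j,\ep_j$. Suppose that a
state $\vp(t_j)$ with values in $[0,1]$ is given, and that
\begin{equation}\label{ind}
y_j:=\vp(t_j)-\psi_j\ \text{ has zero mean},\qquad \|y_j\|_\infty\le\ep\,\delta^N,\qquad
\|\rho\|_{L^\infty(\Omega\times I_j)}\le\ep\le n^{-4}.
\end{equation}
We construct the control on $I_j$. Put
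\[
g:=\nabla\hp(t_j),\qquad G:=\ep^{-1}\nabla\mathcal N e^{\delta^N\Delta}y_j .
\]
By \eqref{heat1}, $\|G\|_{C^\ell}\le C_\ell\,\delta^{N-\ell N/2}$. The aim is to add, in
effect, $\ep\dive(g+G)$ to the state.

Fix a smooth function $\vartheta$ with values in $[0,1]$, equal to $0$ on $[0,1]$ and to
$1$ on $[2,\infty)$, and set
\[
q:=\vartheta(\delta^{-N/2}|g|)\,\frac{g}{|g|^2},\qquad a:=1+G\cdot q,\qquad
B_0:=G\otimes q-q\otimes G .
\]
The chain rule gives $\|q\|_{C^\ell}\le C_\ell\,\delta^{-(1+\ell)N/2}$. Hence
$\|a-1\|_{C^\ell}+\|B_0\|_{C^\ell}\le C_\ell\,\delta^{(1-\ell)N/2}$, and $a\ge1/2$ for
large $j$. Since $q$ is parallel to $g$,
\begin{equation}\label{alg}
a\,g+B_0\,g=g+\vartheta(\delta^{-N/2}|g|)\,G .
\end{equation}

Fix $\beta_0\in C_c^\infty(0,1)$ with $\int\beta_0^2=1$, and let
$\beta(t):=\Lambda^{1/2}\beta_0(\Lambda(t-t_j))$. Then $\int\beta^2=1$, and $\beta$ is
supported in $(t_j,t_j+1/\Lambda)$, which lies in the first half of $I_j$. In case (P)
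let $\omega:=1$. In case (N) take $\omega\in C_c^\infty(\Omega)$ with values in $[0,1]$,
equal to $1$ at distance greater than $1/\Lambda$ from $\partial\Omega$, and with
$\|\omega\|_{C^\ell}\le C_\ell\Lambda^\ell$. Put
\begin{equation}\label{amp}
\alpha:=\beta\,\omega\sqrt a,\qquad B:=\beta^2\omega^2B_0,\qquad\text{so that}\qquad
\|(\alpha,B)\|_{C^\ell(\oO\times I_j)}\le C_\ell\,\Lambda^{1+\ell}.
\end{equation}
With $i':=i+1$ for $i<d$ and $d':=1$, define the skew-symmetric matrices
\[
S:=\sqrt2\sum_{i=1}^d\sin(nx_{i'})\,(e_{i'}\otimes e_i-e_i\otimes e_{i'}),\qquad
A:=\sqrt\ep\,\alpha S+\ep B .
\]
The control is the field $\vb$ with components $v_i:=\sum_l\partial_lA_{il}$. It is
divergence free and compactly supported in $\Omega\times(t_j,t_{j+1})$, and
\begin{equation}\label{vel}
-\vb\cdot\nabla u=\dive(A\nabla u)\ \text{ for smooth }u,\qquad
\|\vb\|_{C^\ell(\oO\times I_j)}\le C_\ell\sqrt\ep\,\Lambda\,n^{\ell+1}.
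\end{equation}
As $\sqrt\ep\le n^{-2}$, we have $|\vb|\le1$ for large $j$.

Let $\vp$ be the associated state on $I_j$. Its first-order response is described by
\[
\xi:=\frac{\sqrt2}{n}\,\alpha\sum_{i=1}^d\partial_i\hp\,\cos(nx_{i'}).
\]
By \eqref{amp}, we have $|\xi|+|\xi_t|\le C\Lambda^2/n$ and
\begin{equation}\label{gradxi}
\nabla\xi=-\sqrt2\,\alpha\sum_{i=1}^d\partial_i\hp\,\sin(nx_{i'})\,e_{i'}+O(\Lambda^2/n).
\end{equation}

\begin{lemma}\label{first}
If $j$ is large and \eqref{ind} holds, then $z:=\vp-\hp-\sqrt\ep\,\xi$ satisfies
\[
\|\vp-\hp\|_{L^\infty(\Omega\times I_j)}+\|\nabla z\|_{L^2(\Omega\times I_j)}
\le C\sqrt\ep\,\Lambda^3/n .
\]
\end{lemma}

\begin{proof}
We apply Proposition~\ref{stab} to $\Phi:=\hp+\sqrt\ep\,\xi$, which is bounded by $2$ for
large $j$. By \eqref{vel}, its residual is
\[
\rho+\sqrt\ep\,\xi_t-\dive\big(\ep B\nabla\hp+\sqrt\ep\,A\nabla\xi+F(\Phi)-F(\hp)\big)
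-\sqrt\ep\,\dive(\alpha S\nabla\hp+\nabla\xi).
\]
Since $|\rho|\le\ep\le\sqrt\ep/n^2$, the first two terms and the field under the first
divergence are $O(\sqrt\ep\,\Lambda^2/n)$. For the last term, \eqref{gradxi} gives
\[
\alpha S\nabla\hp+\nabla\xi=-\sqrt2\,\alpha\sum_{i=1}^d\partial_{i'}\hp\,\sin(nx_{i'})\,e_i
+O(\Lambda^2/n).
\]
Because $i\neq i'$, the divergence of the explicit sum is $\sum_ic_i\sin(nx_{i'})$, where
$c_i:=-\sqrt2\,\partial_i(\alpha\,\partial_{i'}\hp)$. Moreover,
\[
c_i\sin(nx_{i'})=\tfrac1n\,(\partial_{i'}c_i)\cos(nx_{i'})
-\partial_{i'}\big(\tfrac1n\,c_i\cos(nx_{i'})\big),\qquad \|c_i(t)\|_{C^1}\le C\Lambda^3 .
\]
The residual therefore has the form $R_0+\dive R_1$ with
$|R_0|+|R_1|\le C\sqrt\ep\,\Lambda^3/n$, and $R_1$ vanishes near $\partial\Omega$.
Finally, $\xi(t_j)=0$, so $\|z(t_j)\|_\infty\le C\ep$ by \eqref{hj} and \eqref{ind}. The
assertion follows.
\end{proof}

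\paragraph{The adjoint system and the reduction of the error.}
Lemma~\ref{first} is far too rough to determine $\vp(t_{j+1})$ to order $\ep$. For that
we use the adjoint system
\begin{equation}\label{adj}
-p_t=\Delta p-F'(\hp)^*\nabla p\ \text{ in }\Omega\times I_j,\qquad
\partial_{\mathbf n}p=0\ \text{ on }\partial\Omega,\qquad p(t_{j+1})=p_1,
\end{equation}
where $p_1\in C_c^\infty(\Omega)$ and $\|p_1\|_1\le1$. With $s:=t_{j+1}-t$, its solution
satisfies
\begin{equation}\label{pb}
\|p(t)\|_1\le C,\qquad \|\nabla p(t)\|_1\le Cs^{-1/2},\qquad
\|p(t)\|_{C^\ell}\le C_\ell\,s^{-(\ell+d)/2}.
\end{equation}
In case (N) this follows from \eqref{heat1} and \eqref{heat2}. In case (P), the operator
$F'(\hp)^*$ is built from multiplications by smooth functions and convolutions with $L^1$
functions. It is thus bounded on every $W^{\ell,1}$, uniformly in $t$. By Duhamel's
formula and Gronwall's lemma, the backward evolution over a time $s\le1$ is bounded on
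$W^{\ell,1}$ and maps this space into $W^{\ell+1,1}$ with norm at most $C_\ell s^{-1/2}$.
We split the time interval into $\ell+d$ equal parts and use the embedding
$W^{\ell+d,1}\subset C^\ell$ to obtain \eqref{pb}. In particular, in both cases,
\begin{equation}\label{pb2}
\|p(t)\|_{C^\ell}\le C_\ell\,\delta^{-(\ell+d)/2}\le C_\ell\,\Lambda^\ell
\qquad\text{for }\ell\ge1\text{ and }t\in[t_j,t_j+1/\Lambda].
\end{equation}

Call a nonnegative sequence $(\nu_j)$ \emph{rapidly decreasing} if
$\sup_j\nu_j\delta_j^{-\ell}<\infty$ for every $\ell$.

\begin{proposition}\label{step}
There are a constant $K$ and a rapidly decreasing sequence $(\nu_j)$ with
$\nu_j\ge\|\rho\|_{L^\infty(\Omega\times I_j)}$, both independent of $(\ep_j)$ and of the
errors $y_j$, with the following property. If $j$ is large and \eqref{ind} holds, then
$y_{j+1}:=\vp(t_{j+1})-\psi_{j+1}$ has zero mean and
\[
\|y_{j+1}\|_\infty\le K\big(\ep_j\,\delta_j^{N+2}+\nu_j\big).
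\]
\end{proposition}

\begin{proof}
The mean is zero by conservation of mass. Put $W:=F(\vp)-F(\hp)-F'(\hp)(\vp-\hp)$. Then
\[
(\partial_t-\mathcal L)(\vp-\hp-h_j)=\dive(A\nabla\vp+W)-\rho-(\partial_t-\mathcal L)h_j .
\]
We test by $p$ and use \eqref{psij}, \eqref{hj} and \eqref{adj}. With $\iint$ denoting
integration over $\Omega\times I_j$, we find
\begin{equation}\label{dual}
\int_\Omega y_{j+1}\,p_1=\int_\Omega\big(y_j\,p(t_j)+\ep\,g\cdot\nabla p(t_j)\big)
-\iint A\nabla\vp\cdot\nabla p-J_0,
\end{equation}
where
\[
J_0:=\iint W\cdot\nabla p+\iint\big(\rho+(\partial_t-\mathcal L)h_j\big)\,p .
\]
Since $F$ is a polynomial on $L^\infty(\Omega)$, Lemma~\ref{first} yields
$|W|\le C\ep\Lambda^6/n^2\le C\ep/\Lambda$. By \eqref{hj}, \eqref{pb} and the inequality
$1/\Lambda\le\delta^{N+2}$, we conclude that
\begin{equation}\label{J0}
|J_0|\le C\ep\,\delta^{N+2}+C\|\rho\|_{L^\infty(\Omega\times I_j)} .
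\end{equation}

Next, insert $\vp=\hp+\sqrt\ep\,\xi+z$ to write
$\iint A\nabla\vp\cdot\nabla p=J_1+J_2+J_3$, with
\begin{align*}
J_1&:=\sqrt\ep\iint\alpha S\nabla\hp\cdot\nabla p,\\
J_2&:=\iint\big(\ep^{3/2}B\nabla\xi+A\nabla z\big)\cdot\nabla p,\\
J_3&:=\ep\iint\big(\alpha S\nabla\xi+B\nabla\hp\big)\cdot\nabla p .
\end{align*}
All three integrands vanish near $\partial\Omega$ and outside the time interval in
\eqref{pb2}. We treat them in turn.

The integrand of $J_1$ is a sum of products of $\sin(nx_{i'})$ with functions whose
spatial derivatives of order $\ell$ are bounded by $C_\ell\Lambda^{\ell+2}$. Integrating
by parts $\ell\ge1$ times and using $\ep\le1$, we obtain
\begin{equation}\label{J1}
|J_1|\le C_\ell'\,\Lambda^{\ell+2}n^{-\ell}\le C_\ell'\,\delta^\ell .
\end{equation}
The constants $C_\ell'$ do not depend on $j$, $(\ep_i)$, $y_j$ or $p_1$. We define
\[
\nu_j:=\|\rho\|_{L^\infty(\Omega\times I_j)}+\inf_{\ell\ge1}C_\ell'\,\delta_j^\ell,
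\]
which is rapidly decreasing by \eqref{rho}.

For $J_2$ we use $|A|\le C\sqrt\ep\,\Lambda$, Lemma~\ref{first} and \eqref{pb2}:
\begin{equation}\label{J2}
|J_2|\le C\ep^{3/2}\Lambda^3+C\ep\Lambda^5/n\le C\ep/\Lambda .
\end{equation}

The main term is $J_3$. The mean of $\sin(nx_{i'})\,Se_{i'}$ over a period cell is
$-e_i/\sqrt2$. Hence \eqref{gradxi} gives
\[
\alpha S\nabla\xi=\alpha^2\nabla\hp+\alpha^2Z(nx)\nabla\hp+O(\Lambda^3/n),
\]
where $Z$ is a fixed matrix of trigonometric polynomials with zero mean. One integration
by parts in the term containing $Z$ shows that
\[
\ep^{-1}J_3=\int_{I_j}\beta(t)^2\,Y(t)\,dt+O(\Lambda^4/n),\qquad
Y(t):=\int_\Omega\omega^2\big(a\nabla\hp(t)+B_0\nabla\hp(t)\big)\cdot\nabla p(t).
\]
On $[t_j,t_j+1/\Lambda]$ we have $|Y'|\le C\delta^{-(d+3)/2}$, by \eqref{adj} and
\eqref{pb2}. The time integral therefore equals $Y(t_j)+O(\delta^{2N-(d+3)/2})$, and by
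\eqref{alg},
\[
Y(t_j)=\int_\Omega\omega^2\big(g+\vartheta(\delta^{-N/2}|g|)\,G\big)\cdot\nabla p(t_j).
\]
Replacing $\omega$ by $1$ causes an error $O(\delta^{2N-(d+1)/2})$. The factor
$\vartheta$ differs from $1$ only where $|g|\le2\delta^{N/2}$, and by Lemma~\ref{sub}
this set has measure at most $C\delta^{\gamma N/2}$. Since $|G|\le C\delta^N$, replacing
$\vartheta$ by $1$ causes an error $O(\delta^{N+\gamma N/2-(d+1)/2})$. Finally,
$\|e^{\delta^N\Delta}p(t_j)-p(t_j)\|_\infty\le\delta^N\|\Delta p(t_j)\|_\infty$, so that
\[
\int_\Omega G\cdot\nabla p(t_j)=\ep^{-1}\int_\Omega y_j\,e^{\delta^N\Delta}p(t_j)
=\ep^{-1}\int_\Omega y_j\,p(t_j)+O(\delta^{2N-(d+2)/2}).
\]
As $N\ge\gamma N\ge d+7$, each of these errors is $O(\delta^{N+2})$. Thus
\begin{equation}\label{J3}
J_3=\int_\Omega\big(y_j\,p(t_j)+\ep\,g\cdot\nabla p(t_j)\big)+O(\ep\,\delta^{N+2}).
\end{equation}
The integral in \eqref{J3} cancels the first term on the right of \eqref{dual}. We
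combine \eqref{dual}--\eqref{J3} and take the supremum over $p_1$.
\end{proof}

\paragraph{The reachable set.}
We can now solve (EC). The case $\chi=\vp_0$ of the following theorem is the statement
announced in the introduction.

\begin{theorem}\label{main}
Let {\rm (H1)} and {\rm (H3)} hold, and let $\chi:\Omega\to[0,1]$ be measurable with
$\psi\prec\chi$. Then there is $\theta>0$ such that
\[
\psi\in\mathcal R_T(\vp_0)\qquad\text{for all }T\in(0,\theta]
\]
and all $\vp_0$ that satisfy {\rm (H2)}, $\int_\Omega\vp_0=\int_\Omega\chi$ and
$\|\vp_0-\chi\|_1\le\theta$. The control can be chosen to vanish near $t=0$ and to
vanish to infinite order at $t=T$.
\end{theorem}

\begin{proof}
We first choose $(\ep_j)$. Put $\nu_j^*:=\sup_{i\ge j}2^{i-j}\delta_i^{-N-2}\nu_i$. This
sequence is rapidly decreasing, and $\nu_{j+1}^*\le\nu_j^*/2$. Define
$\ep_1:=1+\nu_1^*$ and $\ep_{j+1}:=\max\{\nu_{j+1}^*,\delta_j\ep_j\}$. Then
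\begin{equation}\label{eps}
\nu_j\le\ep_j\delta_j^{N+2},\qquad \delta_j\ep_j\le\ep_{j+1}\le\ep_j/2 .
\end{equation}
For fixed $\ell$, the numbers $b_j:=\ep_j\delta_j^{-\ell}$ satisfy
$b_{j+1}\le\max\{C_\ell,2^\ell\delta_jb_j\}$ and are therefore bounded. So $(\ep_j)$ is
rapidly decreasing. In particular, the last condition in \eqref{ind} holds for all
sufficiently large $j$, and $\psi_j\to\psi$ uniformly.

Next, there is $\theta_1>0$ such that $\tilde\psi\preceq\tilde\chi$ whenever these two
bounded functions have the same integral,
$\|\tilde\psi-\psi\|_\infty\le\theta_1$ and $\|\tilde\chi-\chi\|_1\le\theta_1$. Indeed,
$E_\chi-E_\psi$ has a positive lower bound on a compact interval containing the range of
$\psi$ in its interior. For small $\theta_1$, this interval contains the range of
$\tilde\psi$, and $E_{\tilde\psi}\le E_{\tilde\chi}$ on it. Outside the interval, the
inequality follows from the equality of the integrals.

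By \eqref{duh}, the uncontrolled solution satisfies, for $t\le1$,
\[
\|\vp^0(t)-\chi\|_1\le\|\vp_0-\chi\|_1+\|e^{t\Delta}\chi-\chi\|_1+Ct^{1/2}.
\]
We choose $\theta\le1$ so that the right-hand side is at most $\theta_1$ for
$t\le\theta$ and $\|\vp_0-\chi\|_1\le\theta$.

Let $T\le\theta$, and shift the time interval to $[-T,0]$. Take $j_0$ so large that
$t_{j_0}>-T$, $\|\psi_{j_0}-\psi\|_\infty\le\theta_1$ and $2^{N+1}K\delta_{j_0}\le1$, and
that the earlier largeness requirements hold for all $j\ge j_0$.
Proposition~\ref{approx} provides a control on $[-T,t_{j_0}]$ for which \eqref{ind} holds
with $j=j_0$.

If \eqref{ind} holds for some $j\ge j_0$, we use on $I_j$ the oscillating control
constructed above. Proposition~\ref{step} and \eqref{eps} give
\[
\|y_{j+1}\|_\infty\le2K\ep_j\delta_j^{N+2}
\le2^{N+1}K\delta_j\,\ep_{j+1}\delta_{j+1}^N\le\ep_{j+1}\delta_{j+1}^N,
\]
so \eqref{ind} holds for $j+1$. By induction we obtain a smooth divergence free field on
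$\oO\times[-T,0)$, each piece of which has compact support in space and time.

Since $(\ep_j)$ is rapidly decreasing, while $\Lambda_j$ and $n_j$ are fixed powers of
$1/\delta_j$, estimate \eqref{vel} shows that all derivatives of $\vb$ tend to zero
uniformly as $t\nearrow0$. Hence $\vb$ extends to an admissible control. Its state is
continuous in time, and $\vp(t_j)=\psi_j+y_j\to\psi$. The state at the final time is
therefore $\psi$.
\end{proof}

For an arbitrary time horizon, the theorem turns approximate information into exact
information.

\begin{corollary}
Let {\rm (H1)--(H3)} hold and $T>0$. If $\psi\prec\chi$ for some $\chi$ in the
$L^1$-closure of $\mathcal R_T(\vp_0)$, then $\psi\in\mathcal R_T(\vp_0)$.
\end{corollary}

\begin{proof}
Condition \eqref{strict} is stable under small perturbations of $\chi$ in $L^1(\Omega)$
that preserve its integral. So we may assume that $\chi=\vp(T)$ for some
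$\vb\in\mathcal V_T$. For small $s>0$, multiply $\vb$ by a smooth cutoff in time with
values in $[0,1]$, equal to $1$ up to $T-2s$ and to $0$ from $T-s$ on. By \eqref{duh},
the new state at time $T-s$ tends to $\chi$ in $L^1(\Omega)$ as $s\to0$. For small $s$,
Theorem~\ref{main} applies on $[T-s,T]$.
\end{proof}

For the passive scalar, the conditions of Theorem~\ref{main} are also necessary. We need
two published facts.
\begin{itemize}
\item \emph{Backward uniqueness} \cite{BT}. Let $u$ be smooth on $\oO\times(0,T]$, with
$\partial_{\mathbf n}u=0$ on $\partial\Omega$ and
$\|u_t-\Delta u\|_2\le C\|u\|_{H^1(\Omega)}$. If $u(T)=0$, then $u\equiv0$.
\item \emph{Space-like strong unique continuation} \cite{Fe,EFV}. Let $\mathsf a(x)$ be a
Lipschitz continuous, symmetric, uniformly elliptic matrix on a ball $U$. Let $u$ have
bounded derivatives $u_t$, $\nabla u$, $\nabla^2u$ and satisfy
$|u_t-\dive(\mathsf a\nabla u)|\le C(|u|+|\nabla u|)$ in $U\times(T/2,T]$. If
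$u(\cdot,T)$ vanishes to infinite order at the center of $U$, then it vanishes near the
center.
\end{itemize}

\begin{theorem}\label{char}
Let {\rm (H1)} and {\rm (H2)} hold with $k=0$, and let $\vp_0$ be nonconstant. Then the
following are equivalent:
\begin{itemize}
\item[\rm(i)] $\psi\in\mathcal R_T(\vp_0)$ for some $T>0$;
\item[\rm(ii)] $\psi\in\mathcal R_T(\vp_0)$ for all sufficiently small $T>0$;
\item[\rm(iii)] $\psi\in\mathcal D$, $\psi$ has no flat point, and $\psi\prec\vp_0$.
\end{itemize}
\end{theorem}

\begin{proof}
Assume (iii). Taking $s=\min\psi$ and $s=\max\psi$ in \eqref{strict} shows that
$0<\psi<1$. Hence (H3) holds, and Theorem~\ref{main} gives (ii). Clearly (ii) implies (i).

Now let $\psi=\vp(T)$ for some $\vb\in\mathcal V_T$. By Proposition~\ref{wp}, $\psi$ is
smooth and has the same integral as $\vp_0$. Since $\vb$ vanishes to infinite order on
$\partial\Omega$, so does $\partial_t^\ell\vp-\Delta^\ell\vp$, by induction on $\ell$. As
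$\partial_{\mathbf n}\partial_t^\ell\vp=0$, we obtain $\psi\in\mathcal D$.

Suppose that $x_0$ is a flat point of $\psi$. Then $u:=\vp-\psi(x_0)$ solves
$u_t-\Delta u=-\vb\cdot\nabla u$, and $u(T)$ vanishes to infinite order at $x_0$. If
$x_0\in\partial\Omega$, we extend $u$ evenly in boundary normal coordinates. Thanks to
the Neumann condition, the extension has bounded second derivatives and solves an
equation with Lipschitz leading coefficients and bounded drift. In either case, unique
continuation shows that $\psi$ is constant near $x_0$. The set of flat points is thus
open and closed in $\oO$, and $\psi$ is constant. By backward uniqueness so is $\vp_0$,
a contradiction.

Finally, let $P$ be the linear solution operator $\vp_0\mapsto\vp(T)$ for this velocity.
It preserves constants and integrals. By the strong maximum principle and Hopf's lemma,
it maps nonnegative nonzero functions to functions that are positive on $\oO$. Hence
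every $s\in[\min\psi,\max\psi]$ lies strictly between the essential infimum and supremum
of $\vp_0$. For such $s$,
\[
\psi-s=P\big[(\vp_0-s)_+\big]-P\big[(s-\vp_0)_+\big]
\]
is a difference of two positive functions, so $(\psi-s)_+<P[(\vp_0-s)_+]$ everywhere.
Integration gives $E_\psi(s)<E_{\vp_0}(s)$.
\end{proof}

\begin{remark}
In case (P), let $\psi$ be a nonconstant equilibrium, in the sense that
$f'(\psi)+k*(1-2\psi)$ is constant. If $k$ is analytic, for example a periodic Gaussian,
this relation shows that $\psi$ is analytic and thus satisfies (H3). By
Theorem~\ref{main}, every such pattern with $\psi\prec\vp_0$, stable or not, can be
produced exactly. It persists after the stirring has stopped.
\end{remark}

\begin{remark}
For $k\ne0$, the order condition in Theorem~\ref{main} is sharp up to the cases of
equality. Indeed, if $\psi\in\mathcal R_T(\vp_0)$ for arbitrarily small $T$, then
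\eqref{entropy} gives $\int_\Omega H(\psi)\le\int_\Omega H(\vp_0)$ for all smooth convex
$H$, and hence $\psi\preceq\vp_0$. The condition on flat points cannot simply be dropped
either. Since $\|\dive F(\vp)\|_2\le C\|\nabla\vp\|_2$, backward uniqueness shows that the
uniform state is not reachable from a nonconstant one with a control in $\mathcal V_T$.

For $k\ne0$ we have not decided the cases of equality or the case of nonconstant targets
with flat points, and we have not treated bounded domains. In all our results the
controls act throughout $\Omega$, and the velocities of Proposition~\ref{approx} may be
large. The theorems therefore do not cover prescribed bounds on the control, such as those
imposed in \cite{RS}.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AV} S. Armstrong and V. Vicol, Anomalous diffusion by fractal homogenization,
Ann. PDE 11 (2025).

\bibitem{BT} C. Bardos and L. Tartar, Sur l'unicit\'e r\'etrograde des \'equations
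paraboliques et quelques questions voisines, Arch. Rational Mech. Anal. 50 (1973), 10--25.

\bibitem{BG} Y. Brenier and W. Gangbo, $L^p$ approximation of maps by diffeomorphisms,
Calc. Var. Partial Differential Equations 16 (2003), 147--164.

\bibitem{CCW} A. Carbery, M. Christ and J. Wright, Multidimensional van der Corput and
sublevel set estimates, J. Amer. Math. Soc. 12 (1999), 981--1015.

\bibitem{CKRZ} P. Constantin, A. Kiselev, L. Ryzhik and A. Zlato\v s, Diffusion and mixing
in fluid flow, Ann. of Math. 168 (2008), 643--674.

\bibitem{CC} J.-M. Coron and E. Cr\'epeau, Exact boundary controllability of a nonlinear
KdV equation with critical lengths, J. Eur. Math. Soc. 6 (2004), 367--398.

\bibitem{DL} M. Duprez and P. Lissy, Bilinear local controllability to the trajectories of
the Fokker--Planck equation with a localized control, Ann. Inst. Fourier 72 (2022).

\bibitem{EFV} L. Escauriaza, F. J. Fern\'andez and S. Vessella, Doubling properties of
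caloric functions, Appl. Anal. 85 (2006), 205--223.

\bibitem{FP} A. Fannjiang and G. Papanicolaou, Convection enhanced diffusion for periodic
flows, SIAM J. Appl. Math. 54 (1994), 333--408.

\bibitem{Fe} F. J. Fern\'andez, Unique continuation for parabolic operators II, Comm.
Partial Differential Equations 28 (2003), 1597--1604.

\bibitem{FGR} S. Frigeri, M. Grasselli and E. Rocca, A diffuse interface model for
two-phase incompressible flows with nonlocal interactions and nonconstant mobility,
Nonlinearity 28 (2015), 1257--1293.

\bibitem{FGS} S. Frigeri, M. Grasselli and J. Sprekels, Optimal distributed control of
two-dimensional nonlocal Cahn--Hilliard--Navier--Stokes systems with degenerate mobility
and singular potential, arXiv:1801.02502.

\bibitem{GZ} H. Gajewski and K. Zacharias, On a nonlocal phase separation model, J. Math.
Anal. Appl. 286 (2003), 11--31.

\bibitem{GL} G. Giacomin and J. L. Lebowitz, Phase segregation dynamics in particle
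systems with long range interactions, I: J. Statist. Phys. 87 (1997), 37--61; II: SIAM J.
Appl. Math. 58 (1998), 1707--1729.

\bibitem{HMT} V. Hern\'andez-Santamar\'{\i}a, S. Majumdar and L. de Teresa, Global
controllability of the Cahn--Hilliard equation, arXiv:2512.12562.

\bibitem{LR} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur,
Comm. Partial Differential Equations 20 (1995), 335--356.

\bibitem{MM} S. Majumdar and D. Mondal, Small-time global controllability of a class of
bilinear fourth-order parabolic equations, arXiv:2512.23339.

\bibitem{MD} C. J. Miles and C. R. Doering, Diffusion-limited mixing by incompressible
flows, Nonlinearity 31 (2018); arXiv:1712.07187.

\bibitem{MS} S. Modena and L. Sz\'ekelyhidi, Jr., Non-uniqueness for the transport
equation with Sobolev vector fields, Ann. PDE 4 (2018).

\bibitem{Na} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954), 383--396.

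\bibitem{RS} E. Rocca and J. Sprekels, Optimal distributed control of a nonlocal convective
Cahn--Hilliard equation by the velocity in three dimensions, SIAM J. Control Optim. 53
(2015), 1654--1680.

\bibitem{Ro} K. Rowan, Superexponential dissipation enhancement on $\mathbb T^d$,
arXiv:2509.02081.

\bibitem{Ry} J. V. Ryff, Orbits of $L^1$-functions under doubly stochastic transformations,
Trans. Amer. Math. Soc. 117 (1965), 92--100.

\bibitem{Sh} A. I. Shnirelman, The geometry of the group of diffeomorphisms and the dynamics
of an ideal incompressible fluid, Mat. Sb. 128 (1985), 82--109.

\end{thebibliography}
\end{document}
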